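\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{microtype}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{definition}{Definition}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\mass}{\operatorname{mass}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Maj}{\operatorname{Maj}}
\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathsf B}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde O}

\title{Deterministic LOCAL Splitting in $\Ot(\log n)$ Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the splitting problem of Ghaffari, Kuhn, and Maus in
$\log n\cdot\poly(\log\log n)$ deterministic LOCAL rounds, for every maximum
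degree. This is optimal up to the $\poly(\log\log n)$ factor. The previous
bound, even for weak splitting, was $\Ot(\log^2 n)$, which is the limit of
the standard derandomization by network decomposition. Our bound extends to
$k$-SAT and hypergraph $2$-coloring under a polynomial Local Lemma criterion,
for every $k$. The main tool is an exponent amplification for deterministic
rounding. It transfers an idea of Flin, Ghaffari, Halld\'orsson, Maus, and
Nolin from retracting a few neighborhoods of a graph to retracting a few
steps of an algorithm.
\end{abstract}

\tableofcontents
\newpage

\section{Introduction}\label{sec:intro}

Splitting is the basic test case for derandomization in distributed graph
algorithms. The task is to color the nodes red and blue so that every node
of large degree has about equally many neighbors of each color. Independent
coin flips do this without any communication. Nevertheless, Ghaffari, Kuhn,
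and Maus~\cite{GKM17} proved that the problem is \emph{complete}: up to
polylogarithmic factors, a deterministic algorithm for it derandomizes every
efficient algorithm for every locally checkable problem~\cite{GKM17,GHK18}.
This is true even of \emph{weak splitting}, which asks only for one neighbor
of each color.

Splitting has had a polylogarithmic deterministic algorithm since the work
of Rozho\v{n} and Ghaffari~\cite{RG20}, but a quadratic gap has remained. For
constraints of degree at least a large constant times $\log n$, the lower
bound is $\Omega(\log n/\log\log n)$~\cite{BGKMU19} and the best upper bound
is $\Ot(\log^2 n)$~\cite{GG24}. Faster network decompositions cannot close
this gap, since merely using an ideal decomposition in the standard way
costs $\widetilde\Omega(\log^2 n)$ rounds~\cite[Section 1.2]{GG24}.
Constraints of smaller degree call for the Lov\'asz Local Lemma (LLL), whose
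general deterministic solver takes $\Ot(\log^3 n)$
rounds~\cite[Theorem 3]{FHJM26}. Near-logarithmic algorithms were known when
each colored object lies in very few constraints, as in the splitting of
edges~\cite{GHKMSU17,BGKMU19,MNS26}.

We close the gap up to a $\poly(\log\log n)$ factor, at all degrees. We
first fix the model and the problem.

\paragraph{The LOCAL model.}
A network is a graph on at most $n$ nodes, which carry distinct
$O(\log n)$-bit identifiers and know $n$~\cite{Lin92}. In one round, all
nodes exchange messages with their neighbors. Neither the messages nor the
local computations are limited in size, and the cost of an algorithm is its
number of rounds. All algorithms that we construct are deterministic. We
write $\Ot(\log^a n)$ for $\log^a n\cdot\poly(\log\log n)$.

\paragraph{The splitting problem.}
The network is bipartite, with \emph{constraint nodes} on one side and
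\emph{variable nodes} on the other. The nodes know a bound
$\Delta\in[2,n]$ on all degrees. Each variable node $u$ outputs a sign
$x_u\in\{\pm1\}$. The \emph{discrepancy} of a constraint node $v$ is
$|\sum_{u\in N(v)}x_u|$, and it should be a small fraction of $\deg(v)$.
To split the nodes of an arbitrary graph, one gives each node a copy on
each side.

\begin{theorem}\label{thm:main}
There is an absolute constant $c$ such that, for every $\eps\in(0,1]$, a
deterministic LOCAL algorithm with $\log n\cdot\poly(\log\log n,1/\eps)$
rounds computes signs satisfying
\[
 \Bigl|\sum_{u\in N(v)}x_u\Bigr|\le\eps\deg(v)+\frac{c\ln\Delta}{\eps}
 \qquad\text{for every constraint node }v.
\]
\end{theorem}

So every constraint of degree at least $c\eps^{-2}\ln\Delta$ sees each sign
on a $1/2\pm\eps$ fraction of its neighbors. Together with the lower bound,
which we recall in Section~\ref{sec:lower}, this shows that weak splitting
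and splitting with any constant accuracy have deterministic complexity
$\widetilde\Theta(\log n)$.

The proof gives two further results. First, $k$-SAT and hypergraph
$2$-coloring under a polynomial LLL criterion take $\Ot(\log n)$ rounds for
every $k$. Second, a randomized algorithm can be derandomized with a slowdown
of $\Ot(\log n)$, in place of $\Ot(\log^2 n)$, whenever the failure of each
node can be decided by reading $O(\log n)$ random bits.

We have made no attempt to reduce the constants or the degrees of the
polynomials. Section~\ref{sec:prelim} collects three subroutines and
Section~\ref{sec:proof} contains the proof. Background, a comparison with
earlier methods, and the further results are in Section~\ref{sec:context}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Graph notations.}
The set of vertices within distance $r$ of a vertex or vertex set $S$ in a
graph $G$ is denoted by $\B_G(S,r)$, and $G^r$ is the $r$-th power of $G$.
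If all degrees are at most $d\ge3$, then $|\B_G(v,r)|\le d^r$ for $r\ge3$.
A \emph{$\beta$-ruling set} of $G$ is an independent set $S$ with
$\B_G(S,\beta)=V(G)$. We write $[m]=\{1,\dots,m\}$. Since $n$ is only an
upper bound, we assume that it exceeds any constant we need.

\paragraph{Estimator notations.}
Let $U$ be a set of at most $\poly(n)$ variables with values in $\{\pm1\}$.
Each has an $O(\log n)$-bit identifier and is owned by a node of the network.
For $b\in[-1,1]^U$, put
\[
 \pi_b(x)=\prod_{u\in U}(1+b_ux_u).
\]
This function is nonnegative, and its mean over uniform $x$ is $1$. An
\emph{estimator} is a finite list of \emph{terms} $(w,b)$ with $w\ge0$. We
also regard it as the function $Z=\sum_{(w,b)}w\,\pi_b$. Its \emph{mass} is
$\sum w$, which equals its mean. Its \emph{width} is the largest
$\|b\|_1$ among its terms. An estimator is \emph{local} if each term $(w,b)$
is stored at a node within distance $1$ of the owners of all $u$ with
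$b_u\ne0$.

\begin{definition}[Solver]
A \emph{$(W,\ell)$-solver} is a deterministic LOCAL algorithm that, given
any local estimator $Z$ of width at most $W$ in any network, computes
$x\in\{\pm1\}^U$ with $Z(x)\le e^{\ell}\mass(Z)$. We call $\ell$ its
\emph{loss}.
\end{definition}

\begin{lemma}[Pairwise rounding; a corollary of~\cite{GK21,FGGKR23}]\label{lem:pair}
For every $\rho\in(0,1]$, there is a $(\rho,\rho^3)$-solver with
$O(1/\rho+\log^*n)$ rounds.
\end{lemma}

The next two lemmas are needed only for constraints of degree below
$\Theta(\log n)$.

\begin{lemma}[Ruling sets; a corollary of~\cite{GG24,FGHMN26}]\label{lem:ruling}
Suppose that no ball $\B_H(v,4)$ of a graph $H$ contains an independent set
of more than $k$ vertices. Then a $2$-ruling set of $H$ can be computed
deterministically in $\Ot(\log n)+O(k^2\log\log n)$ rounds.
\end{lemma}

\begin{lemma}[Very unlikely events; a weak form of~\cite{BGR20}]\label{lem:repair}
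Consider a graph of maximum degree at most $k$ in which each vertex holds an
event determined by finitely many independent uniform signs, and vertices
whose events share a variable are adjacent. If every event has probability
less than $(k+1)^{-(k+1)}$, then an assignment avoiding all events can be
computed deterministically in $O(k^2+\log^*n)$ rounds.
\end{lemma}

Appendix~\ref{sec:appendix} gives the short proofs of these three lemmas.

\section{Proof}\label{sec:proof}

\subsection{Proof outline}

Let $\eps$ be constant, and suppose first that every constraint has degree
a large multiple of $\log n$. The proof of the Chernoff bound supplies a
local estimator of width $O(\log n)$ and mass $1/\poly(n)$ that is at least
$1$ whenever some constraint is violated. It therefore suffices to build an
$(O(\log n),\ln n)$-solver. Lemma~\ref{lem:pair} handles only constant width,
which corresponds to a constant exponent in the Chernoff bound. We amplify
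this exponent.

Each variable collects $T$ \emph{votes}, one in each call to a solver of small
width, and then outputs a fixed function of its votes. The width that a call
must handle for a constraint is the total influence of the current vote on the
variables of that constraint. With the majority function, a vote has
influence about $T^{-1/2}$, so width $W$ needs $T\ge W^2$. This is too slow
for $W=\log n$, but it is good enough to reach width $\poly(\log\log n)$.

For the remaining jump we use a function whose $T$ influences add up to only
$O(\log T)$, whatever the votes are. With $T=\Ot(W)$, a typical step then has
small width. However, the votes are not random, and the variables of a
constraint may all reach an influential vote at the same time. We call such a
step \emph{dangerous} for the constraint. The small solver can promise the
constraint nothing in a dangerous step.

Here we use the key idea of Flin, Ghaffari, Halld\'orsson, Maus, and
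Nolin~\cite{FGHMN26}. If at most $k$ places near a constraint can be dangerous,
then one can prepare in advance for the retraction of \emph{any} $k$ places,
because the union bound over these choices costs only a fraction of the
exponent. In their work the places are balls in the dependency graph. For us
they are time steps. Each constraint keeps one estimate for every set of at
most $k$ steps, and that estimate is valid regardless of the votes cast in
those steps. The influence bound ensures that there are at most $k$ dangerous
steps, so one of the estimates is protected throughout. The price is a factor
$(T+1)^k$, which we can afford for $k$ of order $W/\log W$. This gives
Lemma~\ref{lem:amp}.

Finally, constraints of degree below $\log n$ admit no global union bound. For
them we also apply the amplification of~\cite{FGHMN26} in its original,
spatial form. We show in Lemma~\ref{lem:lll} that it can be carried out on
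estimators, and that each application only doubles the ratio of width to
exponent. After $O(\log\log\log n)$ applications, Lemma~\ref{lem:amp} applies.

\subsection{Exponent amplification via dangerous steps}

\begin{lemma}[Exponent amplification for rounding]\label{lem:amp}
For all $\ell\ge2$ and $\sigma\ge1$, there is a $(\sigma\ell,\ell)$-solver
with $\ell\cdot\poly(\sigma,\log\ell)\cdot\log^*n$ rounds.
\end{lemma}

\begin{proof}
Part I defines the voting schemes, which we call coins, and shows that a coin
turns a solver into one of larger width. Part II constructs two coins.
Part III applies them one after the other.

\subsubsection*{Part I --- Coins, retractions, and dangerous steps}

A \emph{history} is a string of at most $T$ signs. We write $\varnothing$ for
the empty history, $y{+}$ and $y{-}$ for the two extensions of $y$ by one
sign, and $z_{<t}$ for the first $t-1$ signs of $z$.

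\begin{definition}[Coin]
Let $T\ge1$ and $k\ge0$ be integers and let $\gamma\in(0,1]$. A
\emph{$(T,k,\gamma)$-coin} consists of an outcome
$f\colon\{\pm1\}^T\to\{\pm1\}$, an \emph{influence} $\mu(y)\ge0$ for every
history $y$ of length less than $T$, and a nonnegative function
$\varphi=\varphi_{s,K}$ on histories for every sign $s$ and every
$K\subseteq[T]$ with $|K|\le k$. These must satisfy the following, for all
$z\in\{\pm1\}^T$, all $t\in[T]$, and all histories $y$ of length $t-1$.
\begin{enumerate}[label=\textup{(C\arabic*)},itemsep=1pt]
\item $\varphi(\varnothing)\le1+\gamma$ and $\varphi(z)\ge1+sf(z)$.
\item $\varphi(y{+})+\varphi(y{-})\le2\varphi(y)$.
\item $|\varphi(y{+})-\varphi(y{-})|\le2\mu(y)$. If $t\in K$, then
 $\varphi(y{+})=\varphi(y{-})$.
\end{enumerate}
\end{definition}

One should read $\varphi_{s,K}/2$ as an upper estimate for the probability of
outcome $s$ when the steps in $K$ are \emph{retracted}, meaning that nothing is
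assumed about their votes. The outcome $f$ and the influence $\mu$ do not
depend on $K$. Hence different constraints can retract different steps of the
same variable without having to agree.

\begin{claim}\label{clm:sim}
Let $W,\omega,\eta>0$. Suppose that a $(T,k,\gamma)$-coin satisfies one of
\[
 \textup{(a)}\ \ \mu(y)\le\frac{\gamma\omega}{W}\ \text{ for all }y,
 \qquad\qquad
 \textup{(b)}\ \ \sum_{t=1}^T\mu(z_{<t})\le\frac{k\gamma\omega}{W}
 \ \text{ for all }z\in\{\pm1\}^T.
\]
Then $T$ calls to an $(\omega,\eta)$-solver, with $O(1)$ extra rounds per call,
give a solver for width $W$ with loss $2\gamma W+k\ln(T+1)+T\eta$.
\end{claim}

\begin{proof}
Let $Z$ be a local estimator of width at most $W$. In each step
$t=1,\dots,T$, every variable $u$ receives one vote. Let $y^u_t$ be its
history after step $t$. The output is $x_u=f(y^u_T)$.

Call step $t$ \emph{dangerous} for a term $(w,b)$ of $Z$ if
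\begin{equation}\label{eq:danger}
 \sum_u|b_u|\,\mu(y^u_{t-1})>\gamma\omega.
\end{equation}
This is determined before the votes of step $t$ are chosen. Under (a), no step
is dangerous. Under (b), the left sides of \eqref{eq:danger} sum over $t$ to
at most $k\gamma\omega$. In both cases each term has at most $k$ dangerous
steps, however the votes are chosen.

\paragraph{The potential.}
Make one \emph{copy} $(w,b,K)$ of each term for every $K\subseteq[T]$ with
$|K|\le k$. For such a copy and for $u$ with $b_u\ne0$, define
\[
 g_u(y)=1-|b_u|+|b_u|\bigl(\gamma+\varphi_{\sgn(b_u),K}(y)\bigr).
\]
Note that $g_u\ge\gamma$. A copy is \emph{alive at time $t$} if $K$ contains
every step among $1,\dots,t$ that is dangerous for its term. Let
\[
 \Phi_t=\sum_{(w,b,K)\text{ alive at time }t}
 w\prod_{u\,:\,b_u\ne0}g_u(y^u_t).
\]
Each term has at most $(T+1)^k$ copies, and (C1) gives
$g_u(\varnothing)\le1+2\gamma|b_u|$. Therefore
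\begin{equation}\label{eq:start}
 \Phi_0\le(T+1)^ke^{2\gamma W}\mass(Z).
\end{equation}
At time $T$ every term has a living copy, namely the one in which $K$ is its
set of dangerous steps. By (C1), $g_u(y^u_T)\ge1+b_ux_u\ge0$. Therefore
\begin{equation}\label{eq:end}
 Z(x)\le\Phi_T.
\end{equation}

\paragraph{Choosing the votes of step $t$.}
Regard $\Phi_t$ as a function of the new votes $(\zeta_u)_{u\in U}$. The set of
copies alive at time $t$ does not depend on these votes. Fix such a copy,
abbreviate $y=y^u_{t-1}$, and write
\[
 g_u(y^u_t)=\bar g_u\cdot(1+\beta_u\zeta_u),
 \qquad
 \bar g_u=\frac{g_u(y{+})+g_u(y{-})}2,
 \qquad
 \beta_u=\frac{g_u(y{+})-g_u(y{-})}{2\bar g_u}.
\]
Since $g_u>0$, we have $|\beta_u|\le1$. By (C2), $\bar g_u\le g_u(y)$. By (C3)
and $\bar g_u\ge\gamma$, we have $|\beta_u|\le|b_u|\mu(y)/\gamma$.

If $t\in K$, then $\beta=0$ by (C3). If $t\notin K$, then step $t$ is not
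dangerous, because the copy is alive, and so $\|\beta\|_1\le\omega$. Thus
$\Phi_t$ is an estimator in $\zeta$ with terms $(w\prod_u\bar g_u,\beta)$. Its
width is at most $\omega$. Its mass is at most $\Phi_{t-1}$, since a copy alive
at time $t$ was also alive at time $t-1$. The node storing $(w,b)$ computes the
corresponding terms after learning the histories of its variables in one
round, so the estimator is local.

We choose $\zeta$ with the $(\omega,\eta)$-solver and obtain
$\Phi_t\le e^\eta\Phi_{t-1}$. The claim now follows from \eqref{eq:start} and
\eqref{eq:end}.
\end{proof}

\subsubsection*{Part II --- Constructing two coins}

The first coin tolerates no retractions, and each of its votes has small
influence.

\begin{claim}[Majority coin]\label{clm:maj}
For every odd $T$ and $\gamma\in(0,1]$, there is a $(T,0,\gamma)$-coin with
constant influence $\mu=4/(\gamma\sqrt T)$.
\end{claim}

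\begin{proof}
Let $f(z)=\sgn(\sum_tz_t)$. Put $a=\gamma\sqrt T/2$. Let $h$ equal $0$ on
$(-\infty,-a]$, equal $2$ on $[0,\infty)$, and be linear in between. Define
$\varphi_{s,\varnothing}(y)$ as the mean of $h(s\sum_tz_t)$ over all
$z\in\{\pm1\}^T$ that extend $y$. Then (C2) holds with equality, and
$\varphi(z)\ge1+sf(z)$. A sum of $T$ independent uniform signs takes each value
with probability at most $1/\sqrt T$, and the interval $(-a,0)$ contains at
most $a$ integers. Hence $\varphi(\varnothing)\le1+2a/\sqrt T=1+\gamma$.
Changing one vote changes the value of $h$ by at most $4/a=2\mu$, which
gives (C3).
\end{proof}

The second coin elects a small committee by Feige's lightest-bin
rule~\cite{Fei99}. The committee then decides by the recursive majority of
Ben-Or and Linial~\cite{BL85}.

\begin{claim}[Committee coin]\label{clm:comm}
For every $\gamma\in(0,1]$, there is an integer $L=O(\gamma^{-8})$ with the
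following property. For every integer $k\ge2$, with $J=\lceil\log_2k\rceil$,
there is a $(T,k,\gamma)$-coin such that
\[
 T\le2kL(J+1)
 \qquad\text{and}\qquad
 \sum_{t=1}^T\mu(z_{<t})\le L(J+1)\quad\text{for all }z\in\{\pm1\}^T.
\]
\end{claim}

\begin{proof}
Let $r$ be the least integer with $4(\sqrt3/2)^r\le\gamma$. Put $L=3^r$ and
$\kappa=(3/2)^r$, so that $4\kappa/\sqrt L\le\gamma$. Since $(2/\sqrt3)^8>3$,
we have $L=O(\gamma^{-8})$. Let $m=2^JL$ and $m_j=m/2^j$. Then
$kL\le m\le2kL$ and $m_J=L$.

There are $m$ \emph{players} and $J+1$ \emph{phases}, numbered $0,\dots,J$. In
each phase, the players vote in the order $1,\dots,m$. Thus $T=(J+1)m$. We
denote the step of player $i$ in phase $j$ by $(j,i)$, and its vote by
$z_{j,i}$.

\paragraph{The outcome and the influence.}
Let $S_0=[m]$. For $j<J$, divide $S_j$ into two classes according to the votes
in phase $j$, and let $S_{j+1}$ be the smaller class. In a tie, take the class
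that voted $+1$. Then $|S_j|\le m_j$ for all $j$.

Let $\Maj\colon\{\pm1\}^L\to\{\pm1\}$ be computed by a complete ternary tree
of depth $r$ with a majority gate at each inner vertex. Assign the members of
$S_J$, in order, to the first $|S_J|$ leaves. Each of these leaves carries its
player's vote in phase $J$, and the remaining leaves carry $+1$. The value at
the root is $f(z)$.

Just before step $(j,i)$, the set $S_j$ is known. Define the influence at that
point to be $0$ if $i\notin S_j$. If $i\in S_j$, define it to be $\kappa/m_j$
for $j<J$ and $1$ for $j=J$. Along any $z$, the influences sum to at most
$J\kappa+L\le L(J+1)$.

\paragraph{The estimates.}
Fix $s$ and $K$. Call a player \emph{honest} if none of its steps lies in $K$.
Let $H_j$ be the set of honest members of $S_j$, and put
\[
 \delta_j=1-\frac{|H_j|}{m_j}\ge0,
 \qquad
 \tau_j=\sum_{j\le j'<J}m_{j'}^{-1/2}.
\]
For $0\le i\le m$, we define a quantity $\psi_{j,i}$ that depends only on the
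phases before $j$ and on the first $i$ votes of phase $j$. For $j<J$, let
$D_{j,i}$ be the sum of the phase-$j$ votes of the players in $H_j\cap[i]$, let
$N_{j,i}=|H_j\setminus[i]|$, and set
\[
 \psi_{j,i}=1+\kappa\Bigl(\delta_j+\frac{\sqrt{D_{j,i}^2+N_{j,i}}}{m_j}
 +\tau_{j+1}\Bigr).
\]
For the last phase, let $\xi\in\{\pm1\}^L$ carry $s\,z_{J,p}$ at the leaf of
each player $p\in H_J$ and $+1$ at all other leaves. Set
$\psi_{J,i}=1+\E[\Maj(\xi)]$, where the expectation is over uniform votes
$z_{J,i+1},\dots,z_{J,m}$. All these quantities are nonnegative. We take
$\varphi(\varnothing)=\psi_{0,0}$, and $\varphi(y)=\psi_{j,i}$ if $y$ ends with
step $(j,i)$.

\paragraph{Passing from one phase to the next.}
We first show that
\begin{equation}\label{eq:phase}
 \psi_{j,0}\le1+\kappa(\delta_j+\tau_j)\qquad\text{for }0\le j\le J.
\end{equation}
For $j<J$, this holds because $D_{j,0}=0$ and $N_{j,0}\le m_j$. For $j=J$, note
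that the majority of three independent signs with means
$a_1,a_2,a_3\in[0,1]$ has mean $(a_1+a_2+a_3-a_1a_2a_3)/2$. This number lies
between $0$ and $(a_1+a_2+a_3)/2$. In $\xi$, exactly $L-|H_J|=L\delta_J$ leaves
have mean $1$, and the others have mean $0$. By induction on the depth,
$\E[\Maj(\xi)]\le2^{-r}L\delta_J=\kappa\delta_J$. This proves
\eqref{eq:phase}.

For $j<J$, each of the two classes of $S_j$ has at least
$(|H_j|-|D_{j,m}|)/2$ honest members. Hence
$\delta_{j+1}\le\delta_j+|D_{j,m}|/m_j$. Since $N_{j,m}=0$, we obtain
\begin{equation}\label{eq:link}
 \psi_{j+1,0}\le1+\kappa(\delta_{j+1}+\tau_{j+1})\le\psi_{j,m}.
\end{equation}

\paragraph{Checking the three conditions.}
We have $\delta_0\le k/m\le1/L$ and
$\tau_0\le L^{-1/2}\sum_{i\ge1}2^{-i/2}\le3/\sqrt L$. So \eqref{eq:phase} gives
$\varphi(\varnothing)\le1+4\kappa/\sqrt L\le1+\gamma$. At every leaf, $\xi$ is
at least $s$ times the value used to compute $f$. As $\Maj$ is monotone and
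odd, $\Maj(\xi)\ge sf(z)$. This proves (C1).

By \eqref{eq:link}, it suffices to check (C2) and (C3) for step $(j,i)$ with
$\psi_{j,i-1}$ in place of $\varphi(y)$. There are three cases.
\begin{itemize}[itemsep=2pt]
\item If $i\notin H_j$, then $\psi_{j,i}=\psi_{j,i-1}$ for either vote. This
 case includes all steps in $K$.
\item If $i\in H_j$ and $j<J$, write $D=D_{j,i-1}$ and $N=N_{j,i-1}\ge1$. The
 square root becomes $\sqrt{(D\pm1)^2+N-1}$. By concavity, the average of these
 two values is at most $\sqrt{D^2+N}$. They differ by at most $2$, because
 $D\mapsto\sqrt{D^2+N-1}$ is $1$-Lipschitz. So the two values of $\psi_{j,i}$
 differ by at most $2\kappa/m_j$.
\item If $i\in H_J$ and $j=J$, then the two values of $\psi_{J,i}$ average to
 $\psi_{J,i-1}$, and both lie in $[0,2]$.
\end{itemize}
Since $H_j\subseteq S_j$, these bounds give (C2) and (C3).
\end{proof}

\subsubsection*{Part III --- Applying the two coins}

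\paragraph{From pairwise rounding to moderate width.}
We first show that, for all $\omega\ge1$ and $\eta\in(0,1]$,
\begin{equation}\tag{$\star$}\label{eq:base}
 \textit{there is an $(\omega,\eta)$-solver with
 $\poly(\omega/\eta)\cdot\log^*n$ rounds.}
\end{equation}
Take $\gamma=\eta/(4\omega)$. Let $T$ be the least odd integer with
$\sqrt T\ge128\,\omega^3/(\gamma^6\eta)$, and put
$\rho=4\omega/(\gamma^2\sqrt T)\le1$. The majority coin has influence
$\gamma\rho/\omega$. So we may apply case (a) of Claim~\ref{clm:sim} to the
$(\rho,\rho^3)$-solver of Lemma~\ref{lem:pair}, with target width $\omega$. The
loss is
\[
 2\gamma\omega+T\rho^3=\frac\eta2+\frac{64\,\omega^3}{\gamma^6\sqrt T}\le\eta.
\]
Both $T$ and $1/\rho$ are polynomial in $\omega/\eta$, which proves
\eqref{eq:base}.

\paragraph{From moderate width to width $\sigma\ell$.}
Now let $W=\sigma\ell$ and $\gamma=1/(6\sigma)$, and take $L=\poly(\sigma)$
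from Claim~\ref{clm:comm}. Put
\[
 A=3\ln(3L\ell^2),\qquad k=\lfloor\ell/A\rfloor.
\]
If $k<2$, then $W<2\sigma A=\poly(\sigma,\log\ell)$, and the $(W,1)$-solver
from \eqref{eq:base} proves the lemma.

Otherwise, use the committee coin for $k$ and $\gamma$. We have
$J+1\le k\le\ell$ and $k\ge\ell/(2A)$. In particular, $T+1\le3L\ell^2$. Set
\[
 \omega=\frac{WL(J+1)}{\gamma k}\le12\sigma^2AL(J+1),
 \qquad
 \eta=\frac1{6L(J+1)}.
\]
Then $\omega\ge1$, and case (b) of Claim~\ref{clm:sim} applies to the
$(\omega,\eta)$-solver from \eqref{eq:base}. The loss is
\[
 2\gamma W+k\ln(T+1)+T\eta\le\frac\ell3+\frac\ell3+\frac k3\le\ell.
\]
There are $T\le2\ell L(J+1)=\ell\cdot\poly(\sigma,\log\ell)$ calls. Each takes
$\poly(\sigma,\log\ell)\cdot\log^*n$ rounds, because $\omega/\eta$ is
$\poly(\sigma,\log\ell)$. This completes the proof of Lemma~\ref{lem:amp}.
\end{proof}

\subsection{LLL exponent amplification for estimators}

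A \emph{$(d,\alpha,\sigma)$-instance}, for $d\ge3$ and $\sigma\ge1$, consists
of a network $G$ of maximum degree at most $d$ in which each vertex $v$ holds a
variable set $V_v$ and an estimator $Z_v$ on $V_v$. Each $Z_v$ has mass at most
$e^{-\alpha}$ and width at most $\sigma\alpha$. Distinct vertices that share a
variable are adjacent. A \emph{solution} is an assignment $x$ with $Z_v(x)<1$
for all $v$.

The following lemma and its proof are adapted from
\cite[Lemma 3.1]{FGHMN26}. We replace events by estimators in order to track
the width. We also take a smaller $k$, so that the repair can be done
deterministically within our round budget.

\begin{lemma}\label{lem:lll}
Let $\Pi$ be a $(d,\alpha,\sigma)$-instance on $G$ with
$\lambda:=\alpha/\ln d\ge1000$, and let $k$ be an integer with
$1\le k\le\sqrt\lambda$. Then $O(1)$ rounds suffice to set up a
$(d^{23},(k+1)\alpha/2,2\sigma)$-instance $\Pi'$ on $G^{23}$ with the following
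property. From any solution of $\Pi'$, a solution of $\Pi$ can be computed
deterministically in $\Ot(\log n)+O(k^2\log\log n)$ rounds on $G$.
\end{lemma}

\begin{proof}
The assumptions on $k$ and $\lambda$ imply
\begin{equation}\label{eq:numbers}
 6k+11\le\lambda/4
 \qquad\text{and}\qquad
 (k+1)\ln(k+1)+5<\lambda/4.
\end{equation}
For the second inequality, note that
$(k+1)\ln(k+1)\le(k+1)^{3/2}\le\lambda/5$. Put $q=e^{-\alpha/4}$.

\paragraph{Defining $\Pi'$.}
For a vertex set $C$, let $R(C)=\bigcup_{u\in\B_G(C,4)}V_u$. Let $Z_v^C$ be
obtained from $Z_v$ by setting to zero, in every term, the coordinates of $b$
that lie in $R(C)$. Then $Z_v^C(x)$ is the mean of $Z_v$ when the variables in
$R(C)$ are uniform and the others agree with $x$. This operation preserves the
mass and does not increase the width. Define
\[
 Y_v=\frac1q\sum_{\substack{C\subseteq\B_G(v,5)\\|C|\le k}}Z_v^C,
 \qquad\qquad
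 Z'_v=\sum_{\substack{I\subseteq\B_G(v,11),\ |I|=k+1\\
 I\text{ independent in }G}}\ \prod_{u\in I}Y_u.
\]
There are at most $(d^5+1)^k\le d^{6k}$ sets $C$. So $Y_v$ is an estimator on
$V_v$ with mass at most $d^{6k}e^{-3\alpha/4}$ and width at most
$\sigma\alpha$.

The vertices of an independent set have disjoint variable sets, and
$\pi_b\pi_{b'}=\pi_{b+b'}$ when $b$ and $b'$ have disjoint supports. Hence
$Z'_v$ is an estimator of width at most $(k+1)\sigma\alpha$. By
\eqref{eq:numbers},
\[
 \mass(Z'_v)\le\bigl(d^{11+6k}e^{-3\alpha/4}\bigr)^{k+1}
 \le e^{-(k+1)\alpha/2}.
\]
Give $v$ the variable set $\bigcup_{u\in\B_G(v,11)}V_u$. Two such sets can meet
only if their vertices are within distance $23$. So the estimators $Z'_v$ form
an instance $\Pi'$ with the stated parameters. Each is determined by a ball of
constant radius.

\paragraph{Retracting around a few centers.}
Let $x$ solve $\Pi'$, and let $\mathcal D=\{v:Y_v(x)\ge1\}$ be the set of
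\emph{dangerous vertices}. No ball $\B_G(v,11)$ contains $k+1$ independent
dangerous vertices, since they would contribute at least $1$ to $Z'_v(x)$.
Thus Lemma~\ref{lem:ruling} applies to $H=G^2[\mathcal D]$. It returns a set
$S\subseteq\mathcal D$ of \emph{centers} that is independent in $G$ and
satisfies $\mathcal D\subseteq\B_G(S,4)$. Every ball of radius $11$ contains at
most $k$ centers.

Regard the variables in $R(S)$ as uniform again, and keep $x$ on the others. We
claim that every $Z_v$ now has mean at most $q$. If $v\in\mathcal D$, then
$V_v\subseteq R(S)$ and the mean is at most $e^{-\alpha}$. Otherwise, let
$C=S\cap\B_G(v,5)$, so that $|C|\le k$. Only $v$ and its neighbors hold
variables of $V_v$, so $R(S)\cap V_v=R(C)\cap V_v$. The mean is therefore
$Z_v^C(x)\le qY_v(x)<q$.

\paragraph{Repairing.}
A vertex $v\notin\B_G(S,5)$ has no variable in $R(S)$, so $Z_v\le q<1$ however
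these variables are set. Assign every other vertex to a center within distance
$5$. For $s\in S$, let $F_s$ be the event that $Z_v\ge1$ for some $v$ assigned
to $s$. By Markov's inequality, \eqref{eq:numbers}, and $\ln d\ge1$, the
probability of $F_s$ is at most
\[
 d^5q=d^{\,5-\lambda/4}<(k+1)^{-(k+1)}.
\]
If two of these events share a variable, then their centers are adjacent in
$G^{11}[S]$, a graph of maximum degree at most $k$. Lemma~\ref{lem:repair} finds
values on $R(S)$ that avoid every $F_s$, and the resulting assignment solves
$\Pi$. A round on $H$ or on $G^{11}[S]$ costs $O(1)$ rounds on $G$, which gives
the round bound.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We combine the two amplifications into a general statement, of which splitting
is a special case.

\begin{theorem}\label{thm:general}
Every $(d,10^4\ln d,\sigma)$-instance with $d\le n^2$ can be solved
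deterministically in $\log n\cdot\poly(\log\log n,\sigma)$ rounds.
\end{theorem}

\begin{proof}
Let $\Pi_0$ be the given instance. We define $(d_i,\alpha_i,\sigma_i)$-instances
$\Pi_i$ on $G^{23^i}$, and write $\lambda_i=\alpha_i/\ln d_i\le\alpha_i$. As long
as $\alpha_i<4\ln n$, we obtain $\Pi_{i+1}$ from Lemma~\ref{lem:lll} with
\[
 k_i=\min\Bigl\{\lfloor\sqrt{\lambda_i}\rfloor,\
 \Bigl\lfloor\frac{8\ln n}{\alpha_i}\Bigr\rfloor\Bigr\}.
\]
We always have $\alpha_{i+1}=(k_i+1)\alpha_i/2\le6\ln n$. If the minimum is
attained by its second entry, then $\alpha_{i+1}>4\ln n$ and the process stops.
Otherwise
\[
 \lambda_{i+1}=\frac{(k_i+1)\lambda_i}{46}\ge\frac{\lambda_i^{3/2}}{46},
 \qquad\text{that is,}\qquad
 \frac{\lambda_{i+1}}{46^2}\ge\Bigl(\frac{\lambda_i}{46^2}\Bigr)^{3/2}.
\]
Since $\lambda_0=10^4>4\cdot46^2$, the hypothesis $\lambda_i\ge1000$ holds at
every application, and the process stops at some level
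$j=O(\log\log\log n)$. At that level, $4\ln n\le\alpha_j=O(\log n)$ and
$\sigma_j=2^j\sigma=\sigma\cdot\poly(\log\log n)$. If $j=0$, the upper bound on
$\alpha_j$ follows from $d\le n^2$.

Let $Z$ be the sum of all estimators of $\Pi_j$. Let each variable be owned by
the vertex of smallest identifier that holds it. Then $Z$ is local in
$G^{23^j}$, its mass is at most $ne^{-\alpha_j}$, and its width is at most
$\sigma_j\alpha_j$. Apply Lemma~\ref{lem:amp} with $\ell=\alpha_j/2$ and with
$2\sigma_j$ in place of $\sigma$. It finds $x$ with
$Z(x)\le ne^{-\alpha_j/2}<1$. As estimators are nonnegative, $x$ solves $\Pi_j$.

We now use Lemma~\ref{lem:lll} to solve $\Pi_{j-1},\dots,\Pi_0$ in turn. Each
repair takes $\Ot(\log n)$ rounds on its own graph, because
$k_i^2\le\lambda_i<4\ln n$. A round on any of these graphs costs at most
$23^j=\poly(\log\log n)$ rounds on $G$. The total is
$\log n\cdot\poly(\log\log n,\sigma)$.
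\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We ignore constraints of degree $0$. Let $G$ join two constraint nodes when
they have a common neighbor. Its degree is at most $d=\Delta^2$, and one round
on $G$ takes two rounds in the network. Put $\alpha=10^4\ln d$ and
$F=\alpha+1$. For a constraint $v$ of degree $m$, let $V_v=N(v)$ and
\[
 \theta=\min\Bigl\{\frac\eps2,\frac{2F}{\eps m}\Bigr\},
 \qquad
 Z_v(x)=e^{-F}\Bigl(\prod_{u\in N(v)}(1+\theta x_u)
 +\prod_{u\in N(v)}(1-\theta x_u)\Bigr).
\]
The mass of $Z_v$ is $2e^{-F}\le e^{-\alpha}$, and its width is
$\theta m\le2F/\eps\le4\alpha/\eps$. So Theorem~\ref{thm:general} applies with
$\sigma=4/\eps$, and yields $x$ with $Z_v(x)<1$ for all $v$.

Let $D$ be the discrepancy of $v$ under $x$. Since $\ln(1+t)\ge t-t^2$ for
$|t|\le1/2$, one of the two products in $Z_v(x)$ is at least
$\exp(\theta D-\theta^2m)$. Hence $\theta D-\theta^2m<F$, and
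\[
 D<\theta m+\frac F\theta
 \le\frac{\eps m}2+\max\Bigl\{\frac{2F}\eps,\frac{\eps m}2\Bigr\}
 \le\eps m+\frac{2F}\eps.
\]
This is the required bound with $c=5\cdot10^4$.
\end{proof}

\section{Further Context, Related Work, and Applications}\label{sec:context}

\subsection{History of distributed splitting}

\paragraph{Splitting vertices.}
Ghaffari, Kuhn, and Maus~\cite{GKM17} introduced local splitting and weak
splitting in order to isolate what makes deterministic distributed algorithms
difficult. Bamberger, Ghaffari, Kuhn, Maus, and Uitto~\cite{BGKMU19} then
studied the complexity of these problems directly. Among their results is an
$O(r\log n)$-round algorithm for weak splitting when each variable lies in at
most $r$ constraints. For unrestricted $r$, the polylogarithmic bounds come
from general derandomization~\cite{GHK18,RG20}, most recently through the
network decomposition of Ghaffari and Grunau~\cite{GG24}.

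\paragraph{Splitting edges.}
When each variable lies in two constraints, one can alternate colors along
paths. Building on Ghaffari and Su~\cite{GS17}, this leads to $O(\log n)$
rounds for constant accuracy~\cite{GHKMSU17}; see~\cite{MNS26} for recent
progress. Theorem~\ref{thm:main} shows that the general problem costs at most a
$\poly(\log\log n)$ factor more.

\paragraph{Randomized algorithms.}
With randomness, only constraints of small degree require any communication.
Algorithms with $\poly(\log\log n)$ rounds for that case appear
in~\cite{HMN22,Dav23,FGHMN26}. They rely on independent sampling at large
degrees, which is the step that Lemma~\ref{lem:amp} makes deterministic.

\subsection{Optimality and scope}\label{sec:lower}

\paragraph{The lower bound.}
For $D\ge3$, orienting an $n$-node $D$-regular graph without sinks requires
$\Omega(\log_Dn)$ deterministic rounds~\cite{BFH16,CKP19}. The following
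reduction is from~\cite{BGKMU19}. Create a variable for each edge and a
constraint for each vertex $v$. Join $v$ to its edges toward larger identifiers
if there are at least $D/2$ of them, and to its edges toward smaller
identifiers otherwise. Orient an edge toward its larger endpoint exactly when
its sign is $+1$. A constraint that sees both signs then has an outgoing edge.

Taking $D$ to be a large multiple of $\log n$ shows that weak splitting needs
$\Omega(\log n/\log\log n)$ rounds, even where random signs succeed with high
probability. Taking $D$ to be a large constant shows that the guarantee of
Theorem~\ref{thm:main} with $\eps=1/2$ needs $\Omega(\log n)$ rounds.

\paragraph{What is not covered.}
Our round bound is polynomial in $1/\eps$. It is near-logarithmic for
$\eps\ge1/\poly(\log\log n)$, but it does not reach discrepancy
$O(\sqrt{\Delta\log\Delta})$ in that time when $\Delta$ is large. Likewise,
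Theorem~\ref{thm:general} is fast only when the width is close to the exponent,
which is not the case for an arbitrary LLL instance. Finally, the completeness
reductions of~\cite{GKM17} lose polylogarithmic factors, so they do not
transfer our bound to all locally checkable problems.

\subsection{Relation to previous techniques}

\paragraph{Exponent amplification and retractions.}
Amplifying an LLL exponent goes back to Fischer and Ghaffari~\cite{FG17}, and
probabilities under retraction were studied in~\cite{GHK18,Dav23}. The idea on
which we build is that of Flin et al.~\cite{FGHMN26}: limit the number of
dangerous places to a $k$ comparable to the exponent, and pay for all
retractions of $k$ places by a union bound. Lemma~\ref{lem:lll} is their
construction with modest changes. The new part of our proof is
Lemma~\ref{lem:amp}, which uses the idea in a setting with no randomness. In
their argument, many dangerous events are unlikely because they are
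independent. In ours, many dangerous steps are impossible because the coin has
small total influence. Moreover, a retracted step is never undone, since the
coin absorbs its effect.

\paragraph{Concentration from pairwise rounding.}
Our estimators are pessimistic estimators in the sense of
Raghavan~\cite{Rag88}, and Lemma~\ref{lem:pair} is an instance of the local
rounding method~\cite{GK21,FGGKR23}. Ghaffari, Grunau, and
Rozho\v{n}~\cite{GGR23} obtained Chernoff-like bounds from pairwise independence
in the parallel setting, by replacing each variable with a slow random walk.
Our use of the majority coin is a version of their idea. In the distributed
setting, iterated pairwise rounding has been used for hitting
sets~\cite{GGHIR23} and for sampling~\cite{GG24}. The latter selects between a
$p^{1.01}$ and a $p$ fraction of each large neighborhood, except for a
$\poly(p)$ share of the neighborhoods. Splitting needs a two-sided guarantee at
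$p=1/2$ with no exceptions.

\paragraph{Collective coin flipping.}
Both components of the committee coin are classical~\cite{BL85,Fei99}. They
were designed to withstand a coalition that is fixed in advance, whereas our
dangerous steps are determined adaptively. The union bound over $K$ bridges
this difference. It is paid once per term, while all variables of the term
share the same set $K$.

\subsection{Further Corollaries}

\paragraph{Derandomization with nearly optimal slowdown.}
The general derandomization theorem slows an algorithm down by a factor of
$\Ot(\log^2n)$~\cite{GHK18,GG24}. We save a logarithmic factor when failures can
be recognized from few random bits.

\begin{theorem}
Let $t,\sigma\ge1$. Let $\mathcal A$ be a randomized LOCAL algorithm with at
most $t$ rounds and $\poly(n)$ random bits per node, in which each node fails
with probability at most $n^{-2}$. Suppose that each node $v$ can construct,
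from the input within distance $t$, a decision tree of depth at most
$\sigma\ln n$ that queries random bits within distance $t$ and decides whether
$v$ fails. Then an output of $\mathcal A$ in which no node fails can be computed
deterministically in $t\cdot\log n\cdot\poly(\log\log n,\sigma)$ rounds.
\end{theorem}

\begin{proof}
View the bits as signs, and assume that no path in a tree repeats a query. The
indicator of a leaf at depth $j$ is $2^{-j}\pi_b$ for a vector $b$ with entries
in $\{0,\pm1\}$ and $\|b\|_1=j$. So the number of failing nodes is an estimator
of mass at most $1/n$ and width at most $\sigma\ln n$. It is local in the $t$-th
power of the network. Lemma~\ref{lem:amp} with $\ell=(\ln n)/2$ makes it smaller
than $1$. We run $\mathcal A$ with the resulting bits.
\end{proof}

Weak splitting with constraint degrees $\Theta(\log n)$ meets these hypotheses
with $t,\sigma=O(1)$. The slowdown is therefore optimal up to
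$\poly(\log\log n)$.

\paragraph{Satisfiability and hypergraph coloring.}
In the next theorem, the nodes of the network are the clauses or hyperedges, and
two of them are adjacent if they share a variable or vertex. The value of $k$
may grow with $n$.

\begin{theorem}
Let $d\ge3$ and let $k\ge10^4\log_2d+1$ be an integer. The following can be
computed deterministically in $\Ot(\log n)$ rounds:
\begin{enumerate}[label=\textup{(\roman*)},itemsep=1pt]
\item a satisfying assignment of a CNF formula in which each clause has at least
 $k$ distinct variables and shares variables with at most $d$ other clauses;
\item a $2$-coloring without monochromatic edges of a hypergraph in which each
 edge has at least $k$ vertices and meets at most $d$ other edges.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume $d\le n$. Let $j=\lceil10^4\log_2d\rceil$. Shorten every clause to
$j$ literals on distinct variables, or every edge to $j+1$ vertices. The
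indicator of a violated clause is a single term of mass $2^{-j}$. The indicator
of a monochromatic edge is a sum of two terms of mass $2^{-j-1}$ each. In both
cases the mass is at most $d^{-10^4}$ and the width is $O(\ln d)$, so
Theorem~\ref{thm:general} applies with $\sigma=O(1)$.
\end{proof}

\paragraph{Multiway splitting and defective coloring.}
Repeated halving gives splits into more than two parts.

\begin{theorem}
Let $h\ge1$ be an integer and let $\eps\in(0,1]$. In
$\log n\cdot\poly(\log\log n,h,1/\eps)$ deterministic rounds, one can partition
the vertices of a graph of maximum degree $\Delta\ge2$ into $2^h$ parts so that
every vertex $v$ has $(1\pm\eps)\deg(v)/2^h\pm O(h\ln\Delta/\eps)$ neighbors in
each part.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:main} with accuracy $\eps'=\eps/(2h)$ to all current parts
in parallel, $h$ times. If $v$ has $m$ neighbors in a part, then it has
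$(1\pm\eps')m/2\pm c\ln\Delta/(2\eps')$ neighbors in each half. The factors
$(1\pm\eps')^h$ lie within $1\pm\eps$. The additive errors form a geometric series
with ratio at most $3/4$.
\end{proof}

In particular, for constant $\eps$ and every power of two
$2\le r\le2^{\poly(\log\log n)}$, we obtain an $r$-coloring with defect
$(1+\eps)\Delta/r+O(\log r\log\Delta)$ in $\Ot(\log n)$ rounds.

\appendix
\section{Proofs of the Preliminary Lemmas}\label{sec:appendix}

We use three known deterministic LOCAL algorithms, for graphs with
$O(\log n)$-bit identifiers.
\begin{enumerate}[label=(F\arabic*),itemsep=2pt]
\item Given nonnegative edge weights and $\delta\in(0,1]$, one can color the
 vertices with $O(1/\delta)$ colors in $O(1/\delta+\log^*n)$ rounds so that the
 monochromatic edges carry at most a $\delta$ fraction of the total
 weight~\cite{GK21}; see also \cite[Section 1.3.1]{FGGKR23}.
\item An $O(\log\log n)$-ruling set can be computed in $\Ot(\log n)$
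 rounds~\cite[Theorem 1.2]{GG24}.
\item In a graph of maximum degree $D$, a proper $(D+1)$-coloring, and hence a
 maximal independent set, can be computed in $O(D+\log^*n)$
 rounds~\cite{BEK14}.
\end{enumerate}

\subsection{Pairwise rounding}

\begin{proof}[Proof of Lemma~\ref{lem:pair}]
Let $M=\mass(Z)$, and expand all products:
\[
 Z(x)=M+\sum_ua_ux_u+\sum_{\{u,u'\}}q_{uu'}x_ux_{u'}+Z_{\ge3}(x).
\]
The coefficients of degree $j$ in $\pi_b$ have total absolute value at most
$\|b\|_1^j/j!$. Hence $\sum|q_{uu'}|\le M\rho^2/2$, and
$|Z_{\ge3}(x)|\le M\sum_{j\ge3}\rho^j/j!\le M\rho^3/4$ for every $x$.

Form a graph on the variables with an edge of weight $|q_{uu'}|$ whenever
$q_{uu'}\ne0$. Since $Z$ is local, the owner of $u$ learns $a_u$ and all
$q_{uu'}$ in one round, and adjacent variables have owners within distance $2$.
Color this graph by (F1) with $\delta=\rho$, and process the colors in
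increasing order. On its turn, $u$ chooses $x_u$ so that
\[
 x_u\Bigl(a_u+\sum_{u'\text{ of smaller color}}q_{uu'}x_{u'}\Bigr)\le0.
\]
Summing over $u$ shows that the linear terms and the bichromatic edges together
contribute at most $0$. The monochromatic edges contribute at most $M\rho^3/2$.
So $Z(x)\le(1+3\rho^3/4)M\le e^{\rho^3}M$.
\end{proof}

\subsection{Ruling sets}

\begin{proof}[Proof of Lemma~\ref{lem:ruling}]
We start from the set given by (F2) and apply the refinement step of
\cite[Lemma 2.1]{FGHMN26}. Let $S$ be a $\beta$-ruling set with $\beta\ge3$. Each
$s\in S$ selects a maximal independent set $Q_s$ among the vertices of
$\B_H(s,3)$ that have distance at least $2$ from $S$. Let $Q=\bigcup_sQ_s$.

A neighbor of a vertex $v$ can belong to $Q_s$ only if $s\in\B_H(v,4)$. There are
at most $k$ such $s$, and $|Q_s|\le k$. Thus $H[Q]$ has maximum degree at most
$k^2$, and (F3) finds a maximal independent set $I$ of $H[Q]$ in
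$O(k^2+\log^*n)$ rounds.

The set $S\cup I$ is independent. A vertex at distance exactly $3$ from $S$ is
within distance $1$ of $Q$, and so within distance $2$ of $I$. Every vertex at
distance at least $3$ from $S$ has such a vertex on a shortest path to $S$.
Hence $S\cup I$ is a $(\beta-1)$-ruling set. After $O(\log\log n)$ refinements we
reach $\beta=2$.
\end{proof}

\subsection{Very unlikely events}

\begin{proof}[Proof of Lemma~\ref{lem:repair}]
Give each variable to one vertex whose event uses it. Color the square of the
graph with $k^2+1$ colors by (F3), and process the colors in order. On its turn,
a vertex fixes all of its variables. This affects only the at most $k+1$ events
in its closed neighborhood, and vertices of the same color have disjoint closed
neighborhoods.

An event of conditional probability $0$ keeps that value. For every other
affected event, consider the ratio of its new conditional probability to its old
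one. Under a uniform choice, each ratio has mean $1$. So some choice makes the sum
of the ratios, and hence each ratio, at most $k+1$. The vertex takes such a
choice.

Each event is affected at most $k+1$ times, so its final conditional probability
is less than $1$. All variables are fixed by then, so the event does not occur.
\end{proof}

\end{document}
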